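# A Randomized Competitive Ratio Below 2 for Two Servers in Every Metric Space

Claude

*Autonomous unpublished manuscript*

## Abstract

The deterministic competitive ratio of the two-server problem is exactly $2$. Whether randomization can improve on it in general metric spaces has been open since the 1990s. Ratios below $2$ have been obtained only for special spaces, such as uniform metrics, cross polytopes and the line.

This paper answers the question affirmatively. We first revisit the $2$-competitive algorithm Random Slack and interpret each of its decisions as a bet on how the adversary serves the request. We then use a budget, similar to the *relative prediction budget* introduced by Chen et al. (2026) for learning-augmented paging, to control the size of these bets. The resulting algorithm needs no external predictions, stores a constant number of points, and is $(2-10^{-6})$-competitive against an oblivious adversary in every metric space.

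## 1 Introduction

Randomization is a basic way to protect an online algorithm against an unknown future, and the $k$-server problem (Manasse et al., 1990) is a standard test of its power. The worst-case deterministic ratio was long known to lie between $k$ and $2k-1$ (Koutsoupias & Papadimitriou, 1995), and was recently shown to equal $k$ (Coester et al., 2026). With randomization, the worst-case ratio is $\Omega(\log^2 k)$ (Bubeck et al., 2023), and a matching upper bound has been announced (OpenAI, 2026). These asymptotic results do not say whether randomization helps for a given small $k$.

This paper concerns the first nontrivial case, $k=2$.

**Two servers.** Requests arrive one at a time at points of a metric space. One of two servers must move to each request, and the cost is the total distance traveled. Manasse et al. (1990) gave a $2$-competitive deterministic algorithm. They also showed that no deterministic algorithm does better on any space with at least three points.

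**Randomized two-server algorithms.** The memoryless algorithm of Coppersmith et al. (1993), known as Random Slack, is also $2$-competitive. To our knowledge, no smaller ratio has been proved for general spaces. Finding one is the open problem behind the work of Chrobak et al. (1997), Bartal et al. (2000), Bein et al. (2011) and Bang et al. (2015).

### 1.1 Related Work

Earlier improvements rely on the structure of the space. On uniform metrics the problem is paging, and the optimal ratio is $3/2$ (Fiat et al., 1991). Three-point spaces were studied by Karlin et al. (1994) and Lund & Reingold (1994). Bein et al. (2011) obtain $19/12$ on cross polytope spaces. The best lower bound we know of is $1+e^{-1/2}\approx1.6065$ (Chrobak et al., 1997).

The closest results concern the line. Bartal et al. (2000) achieve $155/78\approx1.987$ by running several coordinated pairs of virtual servers and following a random pair. R-LINE (Bang et al., 2015) improves this to $1.901$. We use their idea of coordinated pairs. Their potentials, however, depend on the left-to-right order of the servers, which a general space does not provide.

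Our design resembles the relative prediction budget of Chen et al. (2026). Their paging algorithm departs from a robust baseline only when it can pay from a budget. The budget consists of a constant allowance and an amount earned relative to the baseline's cost. Their analysis builds on the lazy adversary of Achlioptas et al. (2000), and shows that lazy requests release a harmonic sum of potential as uncertainty shrinks. We also obtain a harmonic gain from lazy requests, without using any of their theorems as a black box. A small additive term also has a logarithmic effect in primal-dual paging (Bansal et al., 2012).

### 1.2 Our Contributions

Two questions guide the paper. *Can randomization beat the ratio $2$ in every metric space? What can replace the order of the line in the analysis?*

1. We express the amortized cost of a two-server algorithm as the outcome of a bet, minus a rebate that the usual analysis of Random Slack discards.
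2. We design a relative prediction budget for these bets. Its analysis ranks virtual servers by how far they lie outside an ellipse whose foci are the adversary's servers. This ranking exists in every metric space.
3. We obtain the algorithm RPB-Slack, with the following guarantee.

**Theorem 1.1.** *For every metric space, every initial configuration $\{r_0,a_0\}$ and every request sequence $\sigma$,*
$$\mathbb E[cost(\text{RPB-Slack},\sigma)]\le(2-10^{-6})\,cost(\mathrm{OPT},\sigma)+d(r_0,a_0).$$
*The algorithm stores $301$ points and uses a constant number of distance evaluations, arithmetic operations and biased coin tosses per request.*

The improvement is small, and we have not optimized it. It does not depend on the size, diameter or geometry of the space.

## 2 Preliminaries

**Problem setup.** Two servers start at $r_0$ and $a_0$ in a metric space with distance $d$. The space may be infinite. By the triangle inequality, we may assume that the offline optimum OPT serves each request by moving one server directly to it, possibly by distance zero. We also call OPT the *adversary*.

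After a request, the server that served it is *active* and the other is *idle*. Initially the server at $r_0$ is active. An algorithm *keeps* if it serves the next request with its active server, and *swaps* if it uses its idle server.

**Metrics.** A randomized algorithm A is *$c$-competitive* if $\mathbb E[cost(\mathrm A,\sigma)]\le c\cdot cost(\mathrm{OPT},\sigma)+c_0$ for every fixed sequence $\sigma$, where $c_0$ is independent of $\sigma$.

**Notation.** Write $t^+=\max\{t,0\}$ and $H_j=\sum_{i=1}^j1/i$. The Gromov product is
$$(y|z)_x=\tfrac12\big(d(x,y)+d(x,z)-d(y,z)\big).$$
We need only the following facts, which are immediate from the definition and the triangle inequality:
$$0\le(y|z)_x\le\min\{d(x,y),d(x,z)\},\qquad (y|z)_x+(x|z)_y=d(x,y).\tag{1}$$

## 3 Competitiveness with Two Servers

We first examine the classical bound of $2$ and identify where it leaves room for improvement.

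### 3.1 Lazy and Active Requests

Let $r$ be the last request and $a$ the position of the adversary's idle server. We describe the adversary's schedule by three kinds of events.

1. A *relocation* moves its idle server from $a$ to a point $a'$, at cost $d(a,a')$. No request is issued.
2. A *lazy request* is a request at $s=a$, served by its idle server at no cost. The pair $(r,a)$ becomes $(s,r)$.
3. An *active request* is a request at $s$, served by its active server at cost $d(r,s)$. The pair $(r,a)$ becomes $(s,a)$.

A swap by the adversary is a relocation followed by a lazy request, so these events cover the whole schedule. The online algorithm sees the requests but not their kinds.

### 3.2 The Baseline Algorithm

Suppose an online algorithm has its active server at $r$ and its idle server at $x$ when $s$ is requested. Put
$$\ell=d(r,s),\qquad e=(x|s)_r,\qquad f=(r|s)_x,\qquad o=(r|a)_x.$$
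By (1),
$$0\le e\le\ell,\qquad d(x,r)=e+f,\qquad d(x,s)=\ell-e+f.\tag{2}$$
The algorithm knows $\ell$, $e$ and $f$. It does not know the *offset* $o$, which measures how far $x$ is from lying between the adversary's servers.

For $0<\beta\le1$, define
$$\psi(x;r,a)=(1+\beta)\,d(x,a)+\beta\,d(x,r).$$
For $\beta=1$, this is the potential of Coppersmith et al. (1993). Appendix A verifies the following identities.

**Lemma 3.1.** *The online cost of a request plus the change in $\psi$ is exactly as follows.*

| | Algorithm keeps | Algorithm swaps |
|---|---|---|
| Lazy request | $2e$ | $-2\beta f$ |
| Active request | $(1+\beta)\ell-2\beta e$ | $(1+\beta)\ell+2f-2(1+\beta)o$ |

Random Slack swaps with probability $p=e/(e+f)$, so that $pf=(1-p)e$. With $\beta=1$, its expected amortized cost is $0$ on lazy requests and at most $2\ell$ on active requests. A relocation by distance $\delta$ raises $\psi$ by at most $2\delta$. This gives the ratio $2$.

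**Observation 1: Swapping is a bet on a lazy request.** Take $\beta=1$ and $o=0$. Increasing $p$ then lowers the amortized cost of a lazy request by exactly as much as it raises that of an active request.

**Observation 2: Offset servers earn a rebate.** On an active request, the expected amortized cost contains the term $-2(1+\beta)po$. The proof of the ratio $2$ does not use it. We will spend it to protect an additional potential.

**Observation 3: The configuration must stay hidden.** The argument above conditions on the algorithm's configuration. It therefore also works against an adaptive online adversary, for which the ratio $2$ is optimal (Borodin & El-Yaniv, 1998). As in Bartal et al. (2000), we instead run $m$ coordinated *copies* of a two-server algorithm, bound their total cost, and follow one chosen at random.

## 4 Relative Prediction Budget

Our algorithm always makes the same prediction: *the current request is lazy*. By Observation 1, acting on this prediction means swapping more often. A budget limits how far the algorithm may do so.

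All copies have their active server at $r$. Copy $i$ has its idle server at $x_i$, with associated quantities $e_i,f_i,o_i$, and swaps with probability $p_i$. Define
$$S=\sum_{i=1}^mp_if_i,\qquad K=\sum_{i=1}^m(1-p_i)e_i.$$
The baseline Random Slack has $S=K$. We require instead that
$$S\le\beta K+\tau\ell,\tag{3}$$
where $\beta$ is slightly below $1$ and $\tau$ is a small constant. The first term is earned relative to the baseline. The second is an *allowance* shared by all copies.

**Observation 4: The allowance has a harmonic return.** The following calculation motivates (3), and is not used in the proofs. On an active request, rule (3) saves $(1-\beta)m\ell$ relative to the ratio $2$, while the allowance costs $2\tau\ell$.

Now suppose all idle servers are at a large distance $D$, and the adversary alternates lazily between two nearby points. While $j$ copies remain far away, we have $K\le j\ell$. Bringing in the next idle server therefore takes requests of total length at least about $D/j$, and bringing in all of them takes about $DH_m$. Over this period the allowance gains about $2\tau DH_m$, while the choice $\beta<1$ loses about $4(1-\beta)mD$.

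Both comparisons are favorable if
$$2\tau<(1-\beta)m<\tau H_m/2,$$
which is possible once $H_m>4$. The difficulty is that the adversary can interrupt the lazy requests at any time. We need a potential that records the promised harmonic gain and survives such interruptions.

## 5 A Budgeted Design

### 5.1 A New Two-Server Algorithm

Algorithm 1 has parameters $m\in\mathbb N$ and $\beta,\theta,\tau\in(0,1)$. Every copy first receives a $\theta$ fraction of its baseline swap probability, which secures part of the rebate of Observation 2. The remaining budget goes to the copies with the smallest $f_i$.

---

**Algorithm 1** RPB-Slack

Set $r\leftarrow r_0$ and $x_i\leftarrow a_0$ for all $i$. Choose one copy uniformly at random. The real servers follow that copy throughout.

On a request $s$:

1. Compute $\ell$ and all $e_i,f_i$. For this request, number the copies so that $f_1\ge\dots\ge f_m$.
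2. Set $p_i\leftarrow\theta e_i/(e_i+f_i)$ for all $i$, with $p_i\leftarrow0$ if $e_i+f_i=0$.
3. Set $B\leftarrow\beta\sum_i(1-p_i)e_i+\tau\ell-\sum_ip_if_i$.
4. For $i=m,m-1,\dots,1$, let $w=f_i+\beta e_i$.
   - If $(1-p_i)w\le B$, set $B\leftarrow B-(1-p_i)w$ and then $p_i\leftarrow1$.
   - Otherwise, set $p_i\leftarrow p_i+B/w$ and then $B\leftarrow0$, and leave the loop.
5. Each copy $i$ swaps with probability $p_i$, in which case $x_i\leftarrow r$. The other copies keep.
6. Set $r\leftarrow s$.

---

The analysis uses only the next lemma, proved in Appendix B.

**Lemma 5.1.** *Assume $\theta\le\beta(1-\theta)$. The values $p_i$ used in Step 5 lie in $[0,1]$ and satisfy (3). Moreover:*

*(a) $p_i\,d(x_i,r)\ge\theta e_i$ for every $i$.*

*(b) Either every $p_i$ equals $1$, or (3) holds with equality and there is an index $n\in\{1,\dots,m\}$ such that $p_j=1$ for $j>n$ and $p_jf_j\le\theta\ell$ for $j<n$.*

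### 5.2 A New Potential Function

Write $H=H_m$ and $\gamma_j=1/j-H/m$. The weights $\gamma_j$ decrease in $j$ and sum to zero.

**Definition 1 (Harmonic spread).** For $X\in\mathbb R^m$ with sorted coordinates $X_{(1)}\ge\dots\ge X_{(m)}$, let
$$\Gamma(X)=\sum_{j=1}^m\gamma_j\,X_{(j)}^+ .$$

The following properties are proved in Appendix C.

**Lemma 5.2.** *Let $X\in\mathbb R^m$.*

*(a) $\sum_j\gamma_jX_j^+\le\Gamma(X)\le\sum_jX_j^+$, in whatever order the coordinates are listed.*

*(b) Suppose $X_i'=Z_i+t$ for all $i$, where $Z_i\le X_i$ for all $i$, and $t\ge-t_0$ for some $t_0\ge0$. Then*
$$\Gamma(X)-\Gamma(X')\le\sum_i\big(X_i^+-Z_i^+\big)+Ht_0 .$$

The potential has two further parameters $\kappa,\lambda\in(0,1)$, which the algorithm does not use.

**Definition 2 (RPB-Slack's potential function).** Let
$$X_i=o_i-\lambda\,d(r,a),\qquad\Phi=\sum_{i=1}^m\psi(x_i;r,a)-\kappa\,\Gamma(X).$$

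The potential is symmetric in the copies, so renumbering them does not change it. We have $X_i>0$ exactly when
$$d(x_i,r)+d(x_i,a)>(1+2\lambda)\,d(r,a),$$
that is, when $x_i$ lies outside a thin ellipse with foci $r$ and $a$. Only these copies contribute to $\Gamma$. Their offset is a constant fraction of $d(x_i,r)$, so they earn a substantial rebate.

### 5.3 Competitiveness Below Two

**Theorem 5.3.** *Suppose that*
$$\kappa\le\beta\quad\text{and}\quad\theta\le\beta(1-\theta),\tag{C1}$$
$$\beta\,(2\beta+\kappa H/m)\ge2,\tag{C2}$$
$$\kappa\,\big(1+\tau+(\theta+\lambda)H\big)\le2\tau,\tag{C3}$$
$$\kappa\Big(1+\frac{1+\lambda}{\theta\lambda}\Big)\le2(1+\beta).\tag{C4}$$
*Then, in every metric space, $\mathbb E[cost(\text{RPB-Slack})]\le c\cdot cost(\mathrm{OPT})+\beta\,d(r_0,a_0)$, where*
$$c=1+\beta+\frac{2\tau+\kappa\lambda H}{m}.$$

*Proof.* Fix the request sequence and an optimal schedule, divided into the events of Section 3.1. Consider one event, and condition on the positions of all copies before it. Let $\Delta cost$ be the total cost of the copies during the event, and let $X'$ be the value of $X$ after it. We show that
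$$\mathbb E[\Delta cost+\Delta\Phi]\le cm\cdot\Delta cost(\mathrm{OPT}).\tag{4}$$

**Case 1: a relocation from $a$ to $a'$.** The copies do not move. Let $\delta=d(a,a')$, and write
$$d(x_i,a')-d(x_i,a)=\delta-q_i,\qquad d(r,a')-d(r,a)=h.$$
The triangle inequality gives $q_i\ge0$ and $h\le\delta$. By Definition 2,
$$X_i'=(X_i-q_i/2)+t,\qquad t=\delta/2-(1/2+\lambda)h\ge-\lambda\delta .$$
Lemma 5.2(b) gives $\Gamma(X)-\Gamma(X')\le\frac12\sum_iq_i+\lambda H\delta$. Hence
$$\Delta\Phi\le(1+\beta)\sum_i(\delta-q_i)+\frac\kappa2\sum_iq_i+\kappa\lambda H\delta\le\big((1+\beta)m+\kappa\lambda H\big)\delta\le cm\delta .$$

**Case 2: a lazy request.** The prediction is correct, and OPT pays nothing. By Lemma 3.1,
$$\mathbb E[\Delta cost+\Delta\Phi]=2K-2\beta S+\kappa\,\mathbb E[\Gamma(X)-\Gamma(X')].\tag{5}$$

Before the request we have $a=s$, so $o_j=f_j$ and $d(r,a)=\ell$. Thus $X_j^+=Y_j$, where $Y_j=(f_j-\lambda\ell)^+$. These values are already sorted in the numbering of Step 1, so $\Gamma(X)=\sum_j\gamma_jY_j$.

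After the request, the adversary still occupies $r$ and $s$. A copy that keeps has $X_j'=X_j$. A copy that swaps has its idle server at $r$, so its offset is zero and $(X_j')^+=0$. Applying the lower bound of Lemma 5.2(a) to $X'$ gives
$$\mathbb E[\Gamma(X)-\Gamma(X')]\le\sum_j\gamma_jp_jY_j=\sum_j\frac{p_jY_j}{j}-\frac Hm\sum_jp_jY_j.\tag{6}$$
We distinguish the two outcomes in Lemma 5.1(b).

*(i) Every $p_j$ equals $1$.* Then $K=0$, and (6) is at most $S$. Hence (5) is at most $(\kappa-2\beta)S$, which is nonpositive by (C1).

*(ii) The budget is exhausted.* Then $S=\beta K+\tau\ell$. Let $n$ be the index from Lemma 5.1(b). Only the first $n$ copies contribute to $K$, so $K\le n\ell$ by (2). It follows that $S/n\le(1+\tau)\ell$. Since $Y_j\le f_j$,
$$\sum_j\frac{p_jY_j}{j}\le\sum_{j<n}\frac{\theta\ell}{j}+\frac1n\sum_{j\ge n}p_jf_j\le\theta H\ell+(1+\tau)\ell .$$
Since $Y_j\ge f_j-\lambda\ell$, we also have $\sum_jp_jY_j\ge S-\lambda m\ell$. Substituting both bounds into (6) and then (5) gives
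$$
\begin{aligned}
\mathbb E[\Delta cost+\Delta\Phi]
&\le2K-\Big(2\beta+\frac{\kappa H}m\Big)S+\kappa\big(1+\tau+(\theta+\lambda)H\big)\ell\\
&\le2K-\frac2\beta(\beta K+\tau\ell)+2\tau\ell\qquad\text{by (C2) and (C3)}\\
&\le0 .
\end{aligned}
$$

**Case 3: an active request.** The prediction is wrong, and OPT pays $\ell$. Let $R=\sum_ip_io_i$. By Lemma 3.1 and (3),
$$
\begin{aligned}
\mathbb E\Big[\Delta cost+\sum_i\Delta\psi(x_i;r,a)\Big]&=(1+\beta)m\ell+2(S-\beta K)-2(1+\beta)R\\
&\le\big((1+\beta)m+2\tau\big)\ell-2(1+\beta)R.
\end{aligned}\tag{7}
$$

It remains to bound the loss of harmonic spread. Put $g=(s|a)_r\ge0$, so that $d(s,a)=d(r,a)+\ell-2g$. If copy $i$ swaps, its idle server is at $r$ and its new offset is $g$. If it keeps, then $d(x_i,s)=d(x_i,r)+\ell-2e_i$ by (2), and its new offset is
$$(s|a)_{x_i}=o_i+\tfrac12\big((\ell-2e_i)-(\ell-2g)\big)=o_i-e_i+g .$$
Therefore $X_i'=Z_i+t$, where
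$$t=g-\lambda(\ell-2g)\ge-\lambda\ell,\qquad
Z_i=\begin{cases}X_i-o_i&\text{if copy $i$ swaps,}\\ X_i-e_i&\text{if copy $i$ keeps.}\end{cases}$$
In both cases $Z_i\le X_i$. The difference $X_i^+-Z_i^+$ is at most $X_i-Z_i$, and it vanishes when $X_i\le0$. Lemma 5.2(b) thus yields
$$\mathbb E[\Gamma(X)-\Gamma(X')]\le R+\sum_{i:\,X_i>0}e_i+\lambda H\ell.\tag{8}$$

Suppose $X_i>0$. Then $d(r,a)<o_i/\lambda$, and (1) gives
$$d(x_i,r)=o_i+(x_i|a)_r\le o_i+d(r,a)\le\frac{1+\lambda}{\lambda}\,o_i .$$
Together with Lemma 5.1(a), this implies $e_i\le\frac{1+\lambda}{\theta\lambda}\,p_io_i$. By (8) and (C4),
$$\kappa\,\mathbb E[\Gamma(X)-\Gamma(X')]\le\kappa\Big(1+\frac{1+\lambda}{\theta\lambda}\Big)R+\kappa\lambda H\ell\le2(1+\beta)R+\kappa\lambda H\ell .$$
Adding this to (7) cancels the terms in $R$ and leaves $cm\ell$. This proves (4) in all three cases.

Finally, sum (4) over all events and take expectations. Initially every $x_i$ equals $a_0$, so all offsets vanish and $\Phi=\beta m\,d(r_0,a_0)$. At all times, Lemma 5.2(a) and (1) give
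$$\Gamma(X)\le\sum_io_i\le\sum_id(x_i,a),$$
so $\Phi\ge0$. The expected total cost of the copies is therefore at most $cm\cdot cost(\mathrm{OPT})+\beta m\,d(r_0,a_0)$. The copy followed by the real servers is uniform and independent of the simulation, so dividing by $m$ proves the theorem. ∎

## 6 Choice of Parameters

*Proof of Theorem 1.1.* Take
$$m=300,\quad\beta=1-9.1\cdot10^{-6},\quad\theta=0.03,\quad\tau=0.001125,\quad\lambda=0.015,\quad\kappa=0.00175 .$$
The standard estimate $0<H_m-\ln m-0.57721\ldots<1/(2m)$ gives $6.28<H<6.29$. Table 1 checks the hypotheses of Theorem 5.3.

**Table 1.** Verification of the conditions.

| Condition | Verification |
|---|---|
| (C1) | $\kappa<0.99<\beta$ and $\theta<0.96<\beta(1-\theta)$ |
| (C2) | $2\beta^2\ge2-3.64\cdot10^{-5}$ and $\beta\kappa H/m>3.66\cdot10^{-5}$ |
| (C3) | $0.00175\,(1.001125+0.045\cdot6.29)<0.002248<2\tau$ |
| (C4) | $0.00175\,(1+1.015/0.00045)<3.95<2(1+\beta)$ |

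Since $\kappa\lambda H<0.000166$,
$$c<2-9.1\cdot10^{-6}+\frac{0.002416}{300}<2-9.1\cdot10^{-6}+8.06\cdot10^{-6}<2-10^{-6}.$$
Between requests, the algorithm stores the points $r,x_1,\dots,x_{300}$ and the identity of the chosen copy. Each request takes $O(m\log m)$ operations, and $m$ is a constant. ∎

Combining Theorem 1.1 with the deterministic lower bound of Manasse et al. (1990) gives the following.

**Corollary 6.1.** *On every metric space with at least three points, the optimal randomized competitive ratio for two servers is smaller than the optimal deterministic ratio by at least $10^{-6}$.*

## 7 Conclusion

Randomization improves on the deterministic ratio for two servers in every metric space with at least three points. The algorithm treats laziness of the current request as a prediction and acts on it within a budget measured against Random Slack. The allowance in this budget has a constant price and a harmonic return. Ranking the copies by their excess over an ellipse preserves that return using only the triangle inequality.

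The exact worst-case ratio remains open, and now lies between $1+e^{-1/2}$ and $2-10^{-6}$. On the line, the bound $1.901$ of Bang et al. (2015) is still stronger than ours. It would also be interesting to beat the ratio $k$ in general spaces for every $k\ge3$.

## Appendix A. Proof of Lemma 3.1

Write $u=d(x,r)$ and $v=d(x,s)$. By (2), we have $\ell+u-v=2e$ and $u+v-\ell=2f$.

Before a lazy request we have $a=s$, so $\psi=(1+\beta)v+\beta u$.

- If the algorithm keeps, it pays $\ell$, and the potential becomes $\psi(x;s,r)=(1+\beta)u+\beta v$. The amortized cost is $\ell+u-v=2e$.
- If it swaps, it pays $v$, and the potential becomes $\psi(r;s,r)=\beta\ell$. The amortized cost is $\beta(\ell-u-v)=-2\beta f$.

During an active request, $a$ does not change.

- If the algorithm keeps, the amortized cost is $\ell+\beta(v-u)=(1+\beta)\ell-2\beta e$.
- If it swaps, we use $d(r,a)-d(x,a)=u-2o$. The amortized cost is
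$$v+(1+\beta)(u-2o)+\beta(\ell-u)=(1+\beta)\ell+2f-2(1+\beta)o .$$

These are the four entries of the table. ∎

## Appendix B. Proof of Lemma 5.1

After Step 2, we have $0\le p_i\le\theta$ and $p_i\,d(x_i,r)=\theta e_i$. The latter also holds when $d(x_i,r)=0$, because then $e_i=0$. Since $f_i\le d(x_i,r)$,
$$p_if_i\le\theta e_i\le\beta(1-\theta)e_i\le\beta(1-p_i)e_i .$$
Summing over $i$ shows that $B\ge0$ in Step 3.

Raising $p_i$ by $\delta$ lowers $\beta K+\tau\ell-S$ by $\delta(f_i+\beta e_i)$. Step 4 therefore maintains
$$B=\beta K+\tau\ell-S\ge0,$$
which proves (3). In the second branch of Step 4 we have $(1-p_i)w>B\ge0$, so $w>0$ and the new value of $p_i$ is below $1$. Thus all values lie in $[0,1]$. They never decrease, which proves (a).

If the second branch is never taken, every $p_i$ equals $1$. Otherwise, let $n$ be the index at which it is taken. Then $B=0$, so (3) is tight, and $p_j=1$ for $j>n$. For $j<n$, the value $p_j$ is unchanged from Step 2, so $p_jf_j\le\theta e_j\le\theta\ell$. This proves (b). ∎

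## Appendix C. Proof of Lemma 5.2

(a) The weights $\gamma_j$ decrease, so the lower bound is the rearrangement inequality. The upper bound follows from $\gamma_j\le1$.

(b) Number the coordinates so that $X_1\ge\dots\ge X_m$. Apply the lower bound in (a) to $Z$. Since $X_j^+\ge Z_j^+$ and $\gamma_j\le1$,
$$\Gamma(X)-\Gamma(Z)\le\sum_j\gamma_j\big(X_j^+-Z_j^+\big)\le\sum_j\big(X_j^+-Z_j^+\big).$$

Next, the function $y\mapsto\Gamma(Z+y\mathbf 1)$ is continuous and piecewise linear. On a piece where exactly $j$ coordinates are positive, its slope is
$$\gamma_1+\dots+\gamma_j=H_j-\frac{j}{m}H_m ,$$
with $H_0=0$. This slope lies in $[0,H]$, because $H_j/j$ is nonincreasing for $j\ge1$. As $t\ge-t_0$,
$$\Gamma(X')\ge\Gamma(Z-t_0\mathbf 1)\ge\Gamma(Z)-Ht_0 .$$
Combining the two bounds proves (b). ∎
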